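\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Twisted Patterson-Sullivan measures in higher rank\\ and applications to the growth of thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a Zariski dense discrete subgroup of $\SL_n(\R)$, $n\geq 3$.
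We show that either $\Gamma$ is a lattice, or its critical exponent is at most $\frac12+\frac1n$ times that of a lattice.
The growth gap deduced from property~(T) gives a factor which is at least $1-\frac1n$.
A similar statement holds in every split classical group.
The proof rests on a rigidity theorem for arbitrary discrete subgroups of split simple Lie groups: the parameter at the bottom of the spectrum comes from a Levi subgroup, and only the rank one factors of this subgroup let it vary continuously.
This also gives the optimal spectral form of the Corlette--Leuzinger gap in these groups.
\end{abstract}

\noindent{\footnotesize\textbf{Keywords.} Critical exponents, growth gap, thin groups, positive representations, twisted Patterson-Sullivan measure, leafwise measures.\\
\textbf{MSC Classification.} 22E40, 37A17, 22E46, 58J50.}

\tableofcontents

\section{Introduction}

\subsection{Main results}

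Let $G$ be a simple Lie group, $X$ its symmetric space and $o\in X$.
A discrete subgroup $\Gamma$ of $G$ has a critical exponent
\[
h_\Gamma=\limsup_{r\to\infty}\frac1r\ln\left|\{\gamma\in\Gamma : d(o,\gamma o)\leq r\}\right|.
\]
It is at most the volume entropy $h_G$ of $X$, with equality for lattices.
If $G$ has property~(T), then $h_G$ is isolated among the values of $h_\Gamma$.
We are interested in the true size of this gap.
\begin{center}
\emph{How fast can a discrete group grow without being a lattice?}
\end{center}

In higher rank one counts direction by direction.
Let $\kappa\colon G\to\fa^+$ be the Cartan projection.
Quint's \emph{growth indicator} $\psi_\Gamma(v)$ is the homogeneous function which records the exponential growth of $\kappa(\Gamma)$ in thin cones around $v$ \cite{Qui02}.
For a lattice it equals the sum $2\rho$ of the positive roots.
In $\SL_n(\R)$, the vector $\kappa(g)$ lists the logarithms of the singular values of $g$, and we set
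\[
\rho(v)=\frac12\sum_{i<j}(v_i-v_j),\qquad \Theta(v)=\frac12\sum_{i\leq n/2}(v_i-v_{n+1-i}).
\]
The second form is small: $\Theta\leq\frac2n\rho$ on $\fa^+$.
To our knowledge, the best bound valid for all Zariski dense non-lattices is Quint's inequality $\psi_\Gamma\leq2\rho-\Theta$ \cite{Qui03}.
We replace it by $\rho+\Theta$, which is smaller as soon as $n\geq4$.

\begin{theo}\label{main}
Let $n\geq3$ and let $\Gamma$ be a Zariski dense discrete subgroup of $G=\SL_n(\R)$ which is not a lattice.
Then $\psi_\Gamma\leq\rho+\Theta$. Moreover, the following holds for every $\varepsilon>0$.
\begin{enumerate}
\item $h_\Gamma\leq(\frac12+\frac1n)h_G$.
\item $\Gamma$ has $O(T^{n^2/2+\varepsilon})$ elements of norm at most $T$.
\item The matrix coefficients of $L^2(\Gamma\backslash G)$ between functions of $C_c(\Gamma\backslash G)$ belong to $L^{p+\varepsilon}(G)$, where $p=2n/(n-2)$.
\end{enumerate}
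\end{theo}

By comparison, a lattice has about $T^{n^2-n}$ elements of norm at most $T$, and property~(T) gives (3) with $p=2(n-1)$.
Thus $L^2(\Gamma\backslash G)$ is nearly tempered when $n$ is large.
The group $\Gamma$ need not be finitely generated, and no regularity is assumed.
In particular the theorem covers every \emph{thin} subgroup of $\SL_n(\Z)$, i.e.\ every Zariski dense subgroup of infinite index.
The other split classical groups behave in the same way.

\begin{theo}\label{main BCD}
Let $G$ be a split simple Lie group of type $B_r$, $C_r$ $(r\geq2)$ or $D_r$ $(r\geq4)$.
Let $\Gamma$ be a Zariski dense discrete subgroup which is not a lattice.
In the usual coordinates, $\psi_\Gamma(v)\leq\rho(v)+\sum_i|v_i|$.
In particular $h_\Gamma\leq(\frac12+\frac1{r-1})h_G$.
\end{theo}

Both results come from a statement about \emph{all} discrete subgroups.
Let $E_0(\Gamma)$ be the bottom of the spectrum of the Laplacian on $\Gamma\backslash X$.
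In the joint spectrum of the invariant differential operators, it is reached at a single dominant parameter $\lambda_\Gamma$, that we call the \emph{ground parameter}.
It satisfies
\[
E_0(\Gamma)=\|\rho\|^2-\|\lambda_\Gamma\|^2\qquad\text{and}\qquad\psi_\Gamma\leq\rho+\lambda_\Gamma .
\]
Given a subsystem $\Psi$ of the root system, write $\rho_\Psi$ for half the sum of its positive roots.

\begin{theo}\label{quantization}
Let $G$ be a split simple Lie group and $\Gamma$ any discrete subgroup of $G$.
There is a Levi subsystem $\Psi$, with irreducible components $\Psi_i$, such that
\[
\lambda_\Gamma=\sum_i k_i\,\rho_{\Psi_i},\qquad 0<k_i\leq1,
\]
and $k_i=1$ whenever $\Psi_i$ has rank at least two.
\end{theo}

In $\SL_n(\R)$, this says that the coordinates of $\lambda_\Gamma$ split into strings $(\frac{m-1}2,\frac{m-3}2,\dots,\frac{1-m}2)$ and pairs $(s,-s)$ with $0<s\leq\frac12$.
Every Levi subsystem occurs, up to conjugation (Proposition~\ref{examples}).
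We obtain the exact spectral gap.

\begin{coro}\label{gap}
Let $G$ be a split simple Lie group of rank at least two.
The minimum of $E_0(\Gamma)$ over all discrete subgroups which are not lattices equals $\min_Q\|\rho_Q\|^2$.
Here $Q$ runs over the proper parabolic subgroups, and $2\rho_Q$ is the sum of the roots of the unipotent radical of $Q$.
\end{coro}

\subsection{Historical background}

Corlette discovered the growth gap in the quaternionic and octonionic hyperbolic spaces \cite{Cor90}.
Coulon, Dal'bo and Sambusetti proved it for hyperbolic groups with property~(T) \cite{CDS18}.
Coulon, Dougall, Schapira and Tapie then treated strongly positively recurrent actions on hyperbolic spaces \cite{CDST}.
Their tool is a Patterson-Sullivan measure twisted by a \emph{positive} unitary representation.
In their last section they ask for versions of the theory beyond hyperbolicity and for locally compact groups, and what the twisted measure looks like when its exponent is not maximal.
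We take up these three questions for $G$ acting on $L^2(\Gamma\backslash G)$.
For other recent work on growth gaps and co-amenability, see \cite{DY26,DOT26}.

In higher rank, the gap is due to Leuzinger \cite{Leu03} and Quint \cite{Qui03}.
The form $\Theta$ comes from Oh's bounds on matrix coefficients \cite{Oh02}.
Much better estimates are known under regularity assumptions.
For Hitchin groups one has $\psi_\Gamma\leq\rho$ and $L^2(\Gamma\backslash G)$ is tempered, by Kim--Minsky--Oh \cite{KMO24} and Edwards--Oh \cite{EO23}.
Lutsko, Weich and Wolf related $\psi_\Gamma$ to the joint spectrum in general \cite{LWW24}.
Wolf deduced temperedness when the limit cone avoids enough walls \cite{Wol25}.
The parameter $\lambda_\Gamma$ appears, in another guise, in these last two works.
In the other direction, Fr\k{a}czyk and Oh built Zariski dense non-tempered subgroups of infinite covolume in $\mathrm{SO}(n,2)$ \cite{FO24}.

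\subsection{Positive representations}

The arguments of Leuzinger and Quint apply to any unitary representation without invariant vectors.
Such arguments cannot give our results.
For instance, Theorem~\ref{quantization} prevents $\lambda_\Gamma$ from being a parameter of Stein's complementary series of $\SL_{2m}(\R)$, $m\geq2$, although these are unitary.
In the split group $E_8$, with roots of squared length $2$, Corollary~\ref{gap} gives $E_0(\Gamma)\geq841/2$, whereas the minimal representation has Laplace eigenvalue $240$.
The additional information is that $G$ preserves the cone of non-negative functions.
This allows us to take absolute values and complex powers of vectors.

\subsection{Outline of the proofs}

Write $\lambda=\lambda_\Gamma$.
We look at positive approximate ground states on $\Gamma\backslash X$ from a random point.
In the limit we get a random measure on the flag variety, which is a form of the twisted Patterson-Sullivan measure of \cite{CDST}.
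The associated Bowen-Margulis measure is a \emph{probability} measure, invariant under the \emph{whole} diagonal group $A$.
It does not live on $\Gamma\backslash G$, which is why it exists for every $\Gamma$.
If $d_\alpha$ is its dimension along the root $\alpha$, we prove that
\[
2\lambda=\sum_{\alpha>0}(d_\alpha+d_{-\alpha}-1)\,\alpha .
\]
This formula is reminiscent of the temperedness criterion of Benoist and Kobayashi \cite{BK15}.
The high entropy theorem of Einsiedler and Katok \cite{EK03,EK05} constrains the numbers $d_\alpha$, and Theorem~\ref{quantization} follows.
That theorem was applied to finite Bowen-Margulis measures on $\Gamma\backslash G$ by Fr\k{a}czyk and Lee \cite{FL23}.

Suppose now that $\Psi$ has a component of higher rank.
Raising the approximate ground states to the power $1+i\tau$ moves the spectrum in an imaginary direction, as in the cyclicity part of the Perron--Frobenius theorem.
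At the new parameter, property~(T) of the Levi subgroup freezes some coordinates on an open subset of the spectrum.
It follows that $\Gamma$ has purely exponential growth along some singular ray.
In the last step we show that, for a Zariski dense group, this forces $\lambda=\rho$.
It combines Sullivan's shadow argument \cite{Sul79} with a holonomy argument in the spirit of \cite{GR07,Win15}.

\paragraph{Outline of the paper.}
Section~\ref{sec:prelim} collects the harmonic analysis that we need.
The twisted measure is built in Section~\ref{sec:twisted} and analysed in Section~\ref{sec:rigidity}, where Theorem~\ref{quantization} is proved.
Section~\ref{sec:exact} is about purely exponential growth.
The remaining results are proved in Section~\ref{sec:appli}.
Section~\ref{sec:comments} lists what is left open.

\section{Positive eigenfunctions on symmetric spaces}\label{sec:prelim}

\subsection{Notation and classical facts}

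From now on $G$ is the group of real points of a simply connected, almost simple, $\R$-split algebraic group.
The statements above are insensitive to isogenies.
Fix an Iwasawa decomposition $G=KAN$, with $X=G/K$ and $o=K$.
We identify $\fa=\operatorname{Lie}A$ with its dual.
Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system, $W$ the Weyl group and $\fa^+$ the closed positive chamber.
Let $U_\alpha\simeq\R$ be the root groups, $N^-$ the group opposite to $N$, and $P$ the normalizer of $N$.
Set $\cF=G/P$ and $\xi_0=P$.

Given a parabolic subgroup $Q\supset A$, we write $\Psi$ for the root system of its Levi subgroup and $L$ for the group generated by the $U_\alpha$, $\alpha\in\Psi$.
Its unipotent radical is $N_Q$, and $\fa_Q=\Psi^\perp$.
The roots orthogonal to $\rho_Q$ are exactly those of $\Psi$.

\paragraph{Poisson kernels.}
For $\sigma\in\fa_{\mathbf C}$, $\xi=k\xi_0$ and $x=kne^vo$, with $k\in K$ and $n\in N$, set $e_\sigma(x,\xi)=e^{(\rho+\sigma)(v)}$.
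Then
\begin{equation}\label{cocycle}
e_\sigma(gx,g\xi)=e_\sigma(x,\xi)\,e_\sigma(go,g\xi).
\end{equation}
The $K$-invariant probability measure $d\xi$ satisfies $g_*d\xi=e_\rho(go,\xi)d\xi$.
The spherical functions are $\varphi_\sigma(g)=\int e_\sigma(go,\xi)d\xi$.
For $\lambda,v\in\fa^+$ one has
\begin{equation}\label{HC}
\varphi_\lambda(e^v)\leq C(1+\|v\|)^{|\Phi^+|}e^{(\lambda-\rho)(v)}.
\end{equation}
Define $T_gf(ho)=\int_Kf(hkgo)\,dk$.
A function $f$ on $X$ is an \emph{eigenfunction with parameter $\sigma$} if $T_gf=\varphi_\sigma(g)f$ for all $g$.
See \cite[Chapter~IV]{Hel84} for this material.

\begin{theo}[Karpelevi\v c, see {\cite[Chapter~XIII]{GJT98}}]\label{karp}
If $-\Delta f=Ef$ has a positive solution on $X$, then $E=\|\rho\|^2-r^2$ for some $r\geq0$.
Each positive solution equals $\int e_\lambda(\cdot,\xi)\,d\nu(\lambda,\xi)$ for a unique finite measure $\nu$ on $\{\lambda\in\fa^+:\|\lambda\|=r\}\times\cF$.
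\end{theo}

In particular, a positive eigenfunction with parameter $\lambda\in\fa^+$ is represented by a unique measure on $\cF$.

\begin{lemm}[Gindikin--Karpelevi\v c, see {\cite[Chapter~IV, \S6]{Hel84}}]\label{GK}
Let $\lambda\in\fa^+$. Let $\Pi$ be a positive system, with unipotent group $N_\Pi$ and half-sum $\rho'$.
Assume that $\sca\lambda\alpha<0$ for all $\alpha\in\Pi\cap\Phi^-$.
Then $\int_{N_\Pi\cap N^-}e_\lambda(ux,\xi_0)\,du$ converges.
Up to a constant factor, it equals $e^{(\rho'+\lambda)(v)}$ at $x\in N_\Pi e^vo$.
\end{lemm}

We say that $a\in\fa^+\setminus\{0\}$ is \emph{adapted} to $\lambda\in\fa^+$ if every root $\alpha$ with $\alpha(a)>0$ satisfies $\sca\lambda\alpha>0$.

\begin{lemm}\label{asymptotic}
Let $a$ be adapted to $\lambda$.
For every $\sigma\in\fa_{\mathbf C}$ close enough to $\lambda$, the quantity $e^{t(\rho-\sigma)(a)}\varphi_\sigma(e^{ta})$ has a finite non-zero limit as $t\to+\infty$.
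\end{lemm}

\begin{proof}
This is Harish-Chandra's argument.
The stabilizer of $\lambda$ in $W$ fixes $a$, so we may assume that $\re\sigma$ is dominant.
Define $H$ by $g\in Ke^{H(g)}N$, and let $V^-$ be generated by the $U_\alpha$ with $\alpha(a)<0$.
Integrating over the open cell, the quantity is
\[
\int_{V^-}e^{(\sigma-\rho)(H(e^{ta}ue^{-ta}))-(\sigma+\rho)(H(u))}\,du .
\]
For a dominant $\chi$ one has $0\leq\chi(H(e^{ta}ue^{-ta}))\leq\chi(H(u))$.
Fix $\varepsilon>0$ such that $\rho-\varepsilon a$ and $\re\sigma-\varepsilon a$ are dominant for all our $\sigma$.
The integrand is then dominated by $e^{-(\rho+\varepsilon a)(H(u))}$, which is integrable by Lemma~\ref{GK}.
The limit is $\int_{V^-}e^{-(\sigma+\rho)(H(u))}du$.
It is continuous in $\sigma$ and positive at $\lambda$.
\end{proof}

\paragraph{Unitary parameters.}
Call $\sigma$ \emph{unitary} if $\varphi_\sigma$ is positive definite. We use three facts.
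\begin{itemize}
\item[(U1)] For $\SL_2(\R)$, a unitary parameter is real or purely imaginary.
\item[(U2)] For a simple group of rank at least two, $\rho$ is isolated among the unitary parameters (property~(T)).
\item[(U3)] Let $\sigma$ be unitary. Suppose that the Levi subsystem $\Psi$ contains every root orthogonal to $\im\sigma$. Then the restriction of $\sigma$ to the span of $\Psi$ is unitary for $L$.
\end{itemize}
The last one is the reduction to real infinitesimal character \cite[Theorem~16.10]{Kna86}.

\paragraph{Disintegration.}
Let $m$ be a finite measure on a standard Borel $G$-space, with $g_*m=c(g,\cdot)m$ for a Borel cocycle $c$.
Let $p$ be an equivariant map to a homogeneous space, such that $p_*m$ has a continuous cocycle $c'$.
By uniqueness of disintegration and transitivity, the conditional measures can be chosen so that
\begin{equation}\label{disint}
g_*m_y=c(g,\cdot)\,c'(g,gy)^{-1}\,m_{gy}\qquad\text{for \emph{all} $g$ and $y$.}
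\end{equation}

\subsection{The ground parameter}

Let $\Gamma$ be a discrete subgroup of $G$.
The operators $T_g$ on $L^2(\Gamma\backslash X)$ are normal and commute.
Their joint spectrum is a closed $W$-invariant set $\Sigma$ of unitary parameters.
In the spectral decomposition, $T_g$ acts as $\varphi_\sigma(g)$ and $-\Delta$ as $\|\rho\|^2-\sca\sigma\sigma$.
The latter function is proper on $\Sigma$, so it reaches its infimum $E_0(\Gamma)$.

\begin{prop}[Compare with \cite{LWW24,Wol25}]\label{ground}
There is a unique $\lambda=\lambda_\Gamma\in\fa^+$ such that the points of $\Sigma$ where $E_0(\Gamma)$ is reached form the orbit $W\lambda$.
Moreover $-\lambda\in W\lambda$, we have $\|T_g\|=\varphi_\lambda(g)$ for all $g$, and there is a positive $\Gamma$-invariant eigenfunction $\phi_\Gamma$ with parameter $\lambda$.
\end{prop}

\begin{proof}
The positive $\Gamma$-invariant solutions of $-\Delta f=E_0(\Gamma)f$ with $f(o)=1$ form a non-empty compact convex set \cite{Sul87}.
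Let $\phi_\Gamma$ be an extreme point.
By Harnack's inequality, the solution $T_g\phi_\Gamma$ is at most a multiple of $\phi_\Gamma$, hence proportional to it.
So $\phi_\Gamma$ is an eigenfunction, with some parameter $\lambda\in\fa^+$.
Schur's test gives
\[
\|T_g\|\leq\sqrt{\varphi_\lambda(g)\varphi_{-\lambda}(g)} .
\]
Let $\sigma\in\Sigma$ be a point where $E_0(\Gamma)$ is reached.
Then $|\varphi_\sigma|\leq\varphi_\lambda+\varphi_{-\lambda}$, and these three functions have the same Laplace eigenvalue.
By uniqueness in Theorem~\ref{karp}, $\varphi_\sigma$ is a linear combination of $\varphi_\lambda$ and $\varphi_{-\lambda}$.
Distinct spherical functions are linearly independent, so it equals one of them.
Being real and positive definite, it is invariant under $g\mapsto g^{-1}$.
Hence $\varphi_\sigma=\varphi_\lambda=\varphi_{-\lambda}$, and everything follows.
\end{proof}

\begin{lemm}\label{counting}
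For every compact $\Omega\subset G$ there is $C$ such that $|\Gamma\cap\Omega e^v\Omega|\leq Ce^{2\rho(v)}\|T_{e^v}\|$ for all $v\in\fa^+$.
Conversely, given $f,f'\in C_c(\Gamma\backslash X)$, there are $\Omega$ and $C$ such that $e^{2\rho(v)}|\sca{T_{e^v}f}{f'}|\leq C|\Gamma\cap\Omega e^v\Omega|$ for all $v\in\fa^+$.
\end{lemm}

\begin{proof}
Let $O$ be a bounded, open, symmetric, bi-$K$-invariant subset of $G$, and let $f_O(g)=\sum_\gamma\mathbf 1_O(\gamma g)$.
Unfolding gives $\sca{T_{e^v}f_O}{f_O}=\sum_\gamma\vol(Oe^v\cap\gamma O)$.
Recall that $\vol(B\cap e^vBe^{-v})\asymp e^{-2\rho(v)}$ for any bounded neighbourhood $B$ of $1$.
So each term is $O(e^{-2\rho(v)})$, and it vanishes unless $\gamma\in Oe^vO$.
If $O\supset\Omega$, it is at least $ce^{-2\rho(v)}$ for $\gamma\in\Omega e^v\Omega$.
Finally, every function in $C_c(\Gamma\backslash X)$ is dominated by a multiple of some $f_O$.
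\end{proof}

Together with \eqref{HC}, this gives
\begin{equation}\label{upper}
|\Gamma\cap\Omega e^v\Omega|\leq C(1+\|v\|)^{|\Phi^+|}e^{(\rho+\lambda_\Gamma)(v)},
\end{equation}
and in particular $\psi_\Gamma\leq\rho+\lambda_\Gamma$.
If $G$ has rank at least two and $\lambda_\Gamma=\rho$, then $\rho$ is isolated in $\Sigma$ by (U2).
In this case $L^2(\Gamma\backslash G)$ has a non-zero invariant vector, so $\Gamma$ is a lattice.

\section{A twisted Patterson-Sullivan measure}\label{sec:twisted}

From now on $\Gamma$ is fixed. We write $\lambda=\lambda_\Gamma$ and $\psi=\rho+\lambda$.

\subsection{A random eigenfunction}

The group $G$ acts on positive functions $\phi$ on $X$ with $\phi(o)=1$ by
\[
(g\phi)(x)=\phi(g^{-1}x)/\phi(g^{-1}o).
\]
Let $\cE$ be the set of such functions which are eigenfunctions with parameter $\lambda$.
Each one is $\int e_\lambda(\cdot,\xi)d\nu_\phi(\xi)$ for a unique probability measure $\nu_\phi$ on $\cF$.
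Thus $\cE$ is compact and metrizable, and the functions $\ln\phi$ are uniformly Lipschitz.
By \eqref{cocycle},
\begin{equation}\label{nu}
g_*\nu_{g^{-1}\phi}=\phi(go)^{-1}\,e_\lambda(go,\cdot)\,\nu_\phi .
\end{equation}

Recall that a continuous, bi-$K$-invariant, positive definite function is the integral of the $\varphi_\sigma$ against a unique $W$-invariant measure, its \emph{spectral measure}.
Locally uniform convergence of such functions implies weak convergence of their spectral measures.

\begin{prop}\label{random}
There is a probability measure $\PP$ on $\cE$ with the following properties.
\begin{enumerate}
\item $g_*\PP=\phi(go)^2\,\PP$ for every $g\in G$.
\item For every $\tau\in\R$, the function $g\mapsto\int\phi(go)^{1+i\tau}d\PP(\phi)$ is positive definite, and its spectral measure is supported in $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose unit vectors $f_j\in L^2(\Gamma\backslash X)$ whose spectral measures shrink to $W\lambda$.
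We have $\sca{T_g|f_j|}{|f_j|}\geq|\sca{T_gf_j}{f_j}|$, and the right side tends to $\varphi_\lambda(g)=\|T_g\|$.
Hence $(T_g-\varphi_\lambda(g))|f_j|\to0$ for every $g$.
Fix $C>2\|\rho\|$. Apply $\int e^{-Cd(o,go)}T_g\,dg$ to $|f_j|$ and normalize.
We obtain positive unit vectors $F_j$ such that $\ln F_j$ is $C$-Lipschitz and $(T_g-\varphi_\lambda(g))F_j\to0$.

View $F_j$ as a function on $\Gamma\backslash G$.
Pick $y\in\Gamma\backslash G$ with law $F_j(y)^2dy$, and let $\PP_j$ be the law of the function $go\mapsto F_j(yg)/F_j(y)$.
These measures live on the compact space of normalized functions with $C$-Lipschitz logarithm.
Let $\PP$ be a limit point.
As $dy$ is invariant, each $\PP_j$ satisfies (1), hence so does $\PP$. Next,
\[
\int\left|T_g\phi(o)-\varphi_\lambda(g)\right|^2d\PP_j(\phi)=\|T_gF_j-\varphi_\lambda(g)F_j\|^2\longrightarrow0 .
\]
So $T_g\phi(o)=\varphi_\lambda(g)$ on the support of $\PP$.
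This support is $G$-invariant, so it lies in $\cE$. Finally,
\[
\int\phi(go)^{1+i\tau}d\PP_j(\phi)=\int F_j(yg)^{1+i\tau}\,\overline{F_j(y)^{1+i\tau}}\,dy
\]
is the matrix coefficient of the unit vector $F_j^{1+i\tau}$ of $L^2(\Gamma\backslash X)$.
Since $\Sigma$ is closed, (2) follows.
\end{proof}

\paragraph{Remark.}
By (1), the formula
\begin{equation}\label{pi}
\pi_\tau(g)f(\phi)=\phi(go)^{1+i\tau}f(g^{-1}\phi)
\end{equation}
defines a unitary representation on $L^2(\cE,\PP)$, which is positive for $\tau=0$.
Equation~\eqref{nu} says that $(\nu_\phi)$, seen as a measure on $\cF$ with values in $L^2(\cE,\PP)$, is conformal and equivariant up to $\pi_0$.
It is thus a twisted Patterson-Sullivan measure in the sense of \cite{CDST}, evaluated on one vector.
The space $L^2(\cE,\PP)$ replaces the ultra-limit used there.

\subsection{The Bowen-Margulis measure}

Let $\Phi_0$ be the set of roots orthogonal to $\lambda$, and let $\Phi_0^\pm=\Phi_0\cap\Phi^\pm$.
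Let $\Phi_1=\Phi^+\setminus\Phi_0$, and let $U^\pm$ be the group generated by the $U_{\pm\alpha}$, $\alpha\in\Phi_1$.
Let $w$ be the product of the longest elements of $W$ and of the Weyl group of $\Phi_0$.
Since $-\lambda\in W\lambda$, it is an involution with $w\lambda=-\lambda$ and $w\Phi^+=\Phi_0^+\sqcup-\Phi_1$. In particular
\begin{equation}\label{psi}
\psi-w\psi=2\lambda+\sum_{\alpha\in\Phi_1}\alpha .
\end{equation}
Set $\eta_0=w\xi_0$. On $\cE\times\cF\times\cF$, consider the probability measure
\[
\hat\PP=\int\delta_\phi\otimes\nu_\phi\otimes\nu_\phi\;d\PP(\phi).
\]

\begin{prop}\label{BM}
Let $(\phi,\xi,\eta)$ have law $\hat\PP$.
\begin{enumerate}
\item Given $\eta=\eta_0$, we have $\xi=u^{-1}\xi_0$, where $u\in U^-$ has a law proportional to $e_\lambda(uo,\xi_0)\,du$.
\item There is a probability measure $\mu$ on $\cE$ such that, given $(\xi,\eta)=g(\xi_0,\eta_0)$, the law of $\phi$ is $g_*\mu$.
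It is invariant under $A$ and under $U_\alpha$ for every $\alpha\in\Phi_0^+$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{nu} and Proposition~\ref{random}(1), the factors $\phi(go)$ cancel, and
\begin{equation}\label{cancel}
g_*\hat\PP=e_\lambda(go,\xi)\,e_\lambda(go,\eta)\,\hat\PP .
\end{equation}
In particular $\hat\PP$ is $K$-invariant, so $\eta$ has law $d\eta$.
Conditional laws given $\eta$ are understood as in \eqref{disint}.
Let $m_\eta$ be that of $\xi$.
Projecting \eqref{cancel} to the last factor, we get
\[
\int e_\lambda(x,\xi)\,dm_\eta(\xi)=\frac{e_\rho(x,\eta)}{e_\lambda(x,\eta)}=e_{-\lambda}(x,\eta).
\]
Apply Lemma~\ref{GK} with $\Pi=w\Phi^+$.
Since $w\rho+\lambda=w(\rho-\lambda)$, the function $e_{-\lambda}(x,\eta_0)$ is proportional to
\[
\int_{U^-}e_\lambda(ux,\xi_0)\,du=\int_{U^-}e_\lambda(x,u^{-1}\xi_0)\,e_\lambda(uo,\xi_0)\,du .
\]
Uniqueness of the representing measure gives (1).
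Hence $(\xi,\eta)$ lies almost surely in the orbit $G(\xi_0,\eta_0)$.
The cocycle in \eqref{cancel} does not depend on $\phi$.
By \eqref{disint}, the conditional laws of $\phi$ over this orbit are therefore equivariant.
The stabilizer of $(\xi_0,\eta_0)$ contains $A$ and the $U_\alpha$, $\alpha\in\Phi_0^+$. This proves (2).
\end{proof}

\section{Rigidity of the twisted measure}\label{sec:rigidity}

\subsection{Statement}

For $\phi\in\cE$, let $Q(\phi)$ be the stabilizer in $G$ of the Zariski closure of $\supp\nu_\phi$.
The map $\phi\mapsto Q(\phi)$ is Borel and equivariant.
Given a parabolic subgroup $Q\supset A$, let $\cE_Q$ be the set of $\phi\in\cE$ such that
\begin{itemize}
\item $Q(\phi)=Q$;
\item $\phi(ne^vlo)=e^{\rho_Q(v)}\phi(lo)$ for all $n\in N_Q$, $v\in\fa_Q$ and $l\in L$;
\item the restriction of $\phi$ to $Lo$ is an eigenfunction for $L$, with parameter $\lambda$.
\end{itemize}
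This set is $Q$-invariant.
The next result contains Theorem~\ref{quantization}. Its proof occupies the whole section.

\begin{theo}\label{structure}
There is a parabolic subgroup $Q\supset A$ such that $\PP(G\cE_Q)>0$ and $\lambda=\sum_ik_i\rho_{\Psi_i}$.
Here $0<k_i\leq1$, and $k_i=1$ if the component $\Psi_i$ of $\Psi$ has rank at least two.
\end{theo}

\subsection{Leafwise measures}

Fix a cocompact lattice $\Lambda$ of $G$.
Endow $\tilde\cE=\cE\times G/\Lambda$ with the diagonal action and with the product $\tilde\mu$ of $\mu$ and the Haar probability measure.
The second factor only serves to make unipotent subgroups act freely.

Let $U$ be a connected subgroup of $G$, normalized by $A$ and contracted by some element of $A$.
The \emph{leafwise measures} $\mu^U_\omega$ are Radon measures on $U$, defined up to a scalar for almost every $\omega\in\tilde\cE$, whose support contains $1$.
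They are characterized as follows: for any measurable partition of a subset of $\tilde\cE$ into bounded open pieces of $U$-orbits, the conditional measure on the piece of $\omega$ is proportional to the restriction of the image of $\mu_\omega^U$ by $u\mapsto u\omega$.
They satisfy $\mu^U_{a\omega}\propto a\mu^U_\omega a^{-1}$ for $a\in A$.
They are Haar measures if $\tilde\mu$ is $U$-invariant, and Dirac masses if a conull set meets each orbit at most once.
See \cite[\S\S6--7]{EL10}. We write $\mu_\omega^\alpha$ when $U=U_\alpha$.

\begin{theo}[Einsiedler--Katok {\cite[Theorems~8.4 and~8.5]{EK05}}]\label{EK}
The following holds for almost every $\omega$.
\begin{enumerate}
\item For any ordering of the roots of $U$, the measure $\mu^U_\omega$ is proportional to the image of $\bigotimes_\alpha\mu_\omega^\alpha$ by the product map.
\item If $\alpha$, $\beta$ and $\alpha+\beta$ are roots, and neither $\mu_\omega^\alpha$ nor $\mu_\omega^\beta$ is a Dirac mass, then $\mu_\omega^{\alpha+\beta}$ is the Haar measure.
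\end{enumerate}
\end{theo}

These results do not require the space to be homogeneous.
They are proved in \cite{EK05} for a locally free action of $U$ on a locally compact space, normalized by an abelian action which preserves a probability measure.

We now compute the leafwise measures along $U^\pm$.
If $\nu_\phi(U^-\xi_0)=1$, then by \eqref{cocycle} there is a unique Radon measure $\mu_\phi^-$ on $U^-$ which satisfies the first equality below.
If $\nu_\phi(U^+\eta_0)=1$, the second one defines $\mu^+_\phi$:
\begin{equation}\label{mupm}
\phi(x)=\int_{U^-}e_\lambda(ux,\xi_0)\,d\mu^-_\phi(u),\qquad
\phi(x)=\int_{U^+}e_\lambda(ux,\eta_0)\,d\mu^+_\phi(u).
\end{equation}

\begin{lemm}\label{leafwise}
For almost every $\omega=(\phi,y)$, the measures $\mu_\phi^\pm$ are defined, and $\mu_\omega^{U^\pm}\propto\mu_\phi^\pm$.
\end{lemm}

\begin{proof}
The element $w$ exchanges $\xi_0$ with $\eta_0$ and $U^-$ with $U^+$, so it suffices to treat $U^-$.
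Let $\PP'$ be the law of $\phi$ given $\eta=\eta_0$.
Given $\phi$ and $\eta$, the point $\xi$ has law $\nu_\phi$.
Proposition~\ref{BM} describes the law of $(\phi,\xi)$ given $\eta=\eta_0$ in a second way.
It first shows that $\nu_\phi(U^-\xi_0)=1$ for $\PP'$-almost every $\phi$.
This property is $U^-$-invariant, so it also holds $\mu$-almost everywhere.
Next, write $\xi=u^{-1}\xi_0$ and compare the two expressions for the law of $(u\phi,u)$.
After cancelling $e_\lambda(uo,\xi_0)$ and adding the factor $G/\Lambda$, we get for every Borel function $f\geq0$
\begin{equation}\label{transport}
\iint f(\omega,u)\,du\,d\tilde\mu(\omega)=c\iint f(u\omega',u)\,d\mu^-_\phi(u)\,d\tilde\PP'(\omega'),
\end{equation}
where $\omega'=(\phi,y)$ and $\tilde\PP'=\PP'\otimes dy$.

By uniqueness in \eqref{mupm}, the image $\theta_{\omega'}$ of $\mu_\phi^-$ by $u\mapsto u\omega'$ depends only on the orbit $U^-\omega'$, up to a scalar.
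Consider a measurable partition of a set $E$ into bounded open pieces of orbits.
Choose measurably a base point in each piece, and let $s(\omega)\in U^-$ carry this base point to $\omega$.
Fix a probability density $\chi$ on $U^-$, and apply \eqref{transport} to $f(\omega,u)=h(\omega)\chi(u^{-1}s(\omega))$, where $h$ vanishes outside $E$.
The left side is $\int h\,d\tilde\mu$.
On the right, $u^{-1}s(u\omega')$ is the element which carries the base point of the piece of $u\omega'$ to $\omega'$.
It is constant on each piece.
So $\tilde\mu|_E$ is a superposition of restrictions of the measures $\theta_{\omega'}$ to single pieces.
These restrictions are therefore proportional to its conditional measures.
\end{proof}

\subsection{The dimension formula}

Set
\[
d_\alpha(\omega)=\lim_{r\to0}\frac{\ln\mu_\omega^\alpha([-r,r])}{\ln r},\qquad
R(\omega)=\{\alpha\in\Phi:\mu_\omega^\alpha\text{ is not a Dirac mass}\}.
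\]
The limit exists almost everywhere, by Birkhoff's theorem applied to the non-negative function $\ln\mu^\alpha_\omega([-1,1])-\ln\mu^\alpha_\omega([-1/e,1/e])$.
It is the local dimension of a measure on $\R$ at a typical point, so $0\leq d_\alpha\leq1$.
It vanishes when $\alpha\notin R(\omega)$.
Put $k_\alpha=d_\alpha+d_{-\alpha}-1$.

\begin{prop}\label{dimension}
Almost everywhere, $R\cap\Phi_0=\Phi_0^+$ and $2\lambda=\sum_{\alpha>0}k_\alpha\,\alpha$.
\end{prop}

\begin{proof}
If $\alpha\in\Phi_0^+$, then $\tilde\mu$ is $U_\alpha$-invariant, so $d_\alpha=1$.
If $\alpha\in\Phi_0^-$ and $u\in U_\alpha\setminus\{1\}$, then $uU^-\xi_0=U^-u\xi_0$ is disjoint from $U^-\xi_0$.
So the conull set where $\nu_\phi(U^-\xi_0)=1$ meets each $U_\alpha$-orbit at most once, and $\alpha\notin R$.
This proves the first claim, and shows that $k_\alpha=0$ on $\Phi_0$.

Let $v$ be in the interior of $\fa^+$, and let $a=e^v$.
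The quantities $\ln\phi(a^no)$ are the Birkhoff sums of a bounded function.
Hence $\frac1n\ln\phi(a^no)$ converges almost surely to the same limit $\chi$ as $n\to+\infty$ and as $n\to-\infty$.
Let $B^\pm\subset U^\pm$ be the product of the intervals $[-1,1]$ of the root groups.
From \eqref{mupm} we get
\begin{align*}
\mu^-_{a^{-n}\phi}(B^-)&=\phi(a^no)^{-1}\,e^{n\psi(v)}\,\mu_\phi^-(a^nB^-a^{-n}),\\
\mu^+_{a^{n}\phi}(B^+)&=\phi(a^{-n}o)^{-1}\,e^{-n(w\psi)(v)}\,\mu_\phi^+(a^{-n}B^+a^{n}).
\end{align*}
By Poincar\'e recurrence, the left sides stay in a compact subset of $(0,\infty)$ along a subsequence.
The measures on the right are products, by Lemma~\ref{leafwise} and Theorem~\ref{EK}(1).
Taking logarithms and dividing by $n$, we obtain
\[
\sum_{\alpha\in\Phi_1}d_{-\alpha}\,\alpha(v)=\psi(v)-\chi,\qquad
\sum_{\alpha\in\Phi_1}d_{\alpha}\,\alpha(v)=-(w\psi)(v)+\chi .
\]
Add these equalities, use \eqref{psi}, and let $v$ run over a basis of $\fa$.
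\end{proof}

\subsection{The parabolic subgroup}

Fix a typical $\omega=(\phi,y)$.
By Theorem~\ref{EK}(2), the set $R=R(\omega)$ is closed: a root which is a sum of two elements of $R$ lies in $R$.
Hence $\Psi=R\cap-R$ is a root subsystem.
It is disjoint from $\Phi_0$ by Proposition~\ref{dimension}.

\begin{lemm}\label{roots}
We have $R\cup-R=\Phi$ and $\lambda=\sum_ik_i\rho_{\Psi_i}$, where $k_i\in(0,1]$ is the common value of $k_\alpha$ on $\Psi_i$.
If $\Psi_i$ has rank at least two, then $k_i=1$.
Moreover $\mu^\beta_\omega$ is the Haar measure for every $\beta\in R\setminus(\Psi\cup\Phi_0)$.
\end{lemm}

\begin{proof}
Let $\alpha\in\Psi$, and let $\beta\neq\pm\alpha$ be a root which is not orthogonal to $\alpha$.
The $\alpha$-string through $\beta$ has at least two elements. Theorem~\ref{EK}(2) gives the following alternative.
\begin{itemize}
\item[$(*)$] Either this string is disjoint from $R$, or the leafwise measures of all its elements are Haar measures.
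\end{itemize}
Consequently $k_\beta\in\{-1,0,1\}$ for such $\beta$, and the even function $k$ on $\Phi$ is invariant under the reflection $s_\alpha$.
Also $k=1$ on the components of $\Psi$ of rank at least two.
Outside $\Psi$ we have $k\leq0$.
Proposition~\ref{dimension} thus reads
\[
2\lambda=2\sum_ik_i\rho_{\Psi_i}-\delta,\qquad\text{where}\quad\delta=\sum_{\beta\in\Phi^+\setminus\Psi}|k_\beta|\,\beta .
\]

Let $\alpha$ be a simple root of $\Psi\cap\Phi^+$. We claim that $\sca\delta{\alpha^\vee}$ is a non-negative even integer.
The roots $\beta$ with $s_\alpha\beta>0$ are permuted by $s_\alpha$, so their total contribution vanishes.
Each remaining $\beta$ has $\sca\beta{\alpha^\vee}\geq1$ and $|k_\beta|\in\{0,1\}$.
These come in pairs $\{\beta,-s_\alpha\beta\}$ of distinct roots with equal contributions, which proves the claim.
On the other hand $\alpha\notin\Phi_0$, so
\[
0<2\sca\lambda{\alpha^\vee}=2k_\alpha-\sca\delta{\alpha^\vee}\leq2-\sca\delta{\alpha^\vee}.
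\]
Hence $\sca\delta{\alpha^\vee}=0$ and $k_\alpha>0$.

It follows that $\delta$ is orthogonal to $\Psi$.
As $\lambda$ is dominant, $0\leq2\sca\lambda\delta=-\|\delta\|^2$.
So $\delta=0$, which means that $k_\beta=0$ for all $\beta\notin\Psi$.
In particular one of $\pm\beta$ lies in $R$, and $\lambda$ has the announced form.
Finally, a root $\beta\in R\setminus(\Psi\cup\Phi_0)$ is not orthogonal to $\lambda$, hence not to $\Psi$, and $(*)$ applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
A closed set $R$ with $R\cup-R=\Phi$ is the set of roots of a parabolic subgroup $Q\supset A$, with Levi subsystem $\Psi$.
We check that $\phi\in\cE_Q$.

By Theorem~\ref{EK}(1) and Lemma~\ref{roots}, $\mu_\phi^-$ is the product of the Haar measure of $U^-\cap N_Q$ and a measure $\mu'$ on $U^-\cap L$.
Let $\Pi$ be the positive system formed by $R\setminus\Psi$ and $\Psi\cap\Phi^+$.
Since $R$ is disjoint from $\Phi_0^-$, we have $N_\Pi\cap N^-=U^-\cap N_Q$.
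By \eqref{mupm} and Lemma~\ref{GK},
\[
\phi(x)=c\int_{U^-\cap L}f(ux)\,d\mu'(u),\qquad\text{where}\quad f(N_\Pi e^vo)=e^{(\rho_Q+\rho_\Psi+\lambda)(v)}.
\]
The group $L$ normalizes $N_Q$ and centralizes $\fa_Q$. The form $\rho_\Psi+\lambda$ vanishes on $\fa_Q$.
The restriction of $f$ to $Lo$ is a Poisson kernel of $L$ with parameter $\lambda$.
This gives the last two conditions defining $\cE_Q$.

For $\alpha\in R\cap\Phi^-$ we have $d_\alpha>0$, so $\mu_\omega^\alpha$ has infinite support.
Hence $\supp\mu_\phi^-$ is Zariski dense in $N^-\cap Q$, and the Zariski closure of $\supp\nu_\phi$ is that of $Q\xi_0$.
Its dimension is $|R\cap\Phi^-|$.
Its stabilizer $Q(\phi)$ is a parabolic subgroup, with set of roots $R'\supset R$.
The orbit $Q(\phi)\xi_0$ has dimension $|R'\cap\Phi^-|$.
So $R'\setminus R$ consists of positive roots, which are not in $\Phi_0$, and $\lambda$ is positive on each of them.
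But $R'\setminus R$ is invariant under the Weyl group of $\Psi$.
The sum of its elements is therefore orthogonal to $\Psi$, hence to $\lambda$.
Thus $R'=R$ and $Q(\phi)=Q$.

Only finitely many parabolic subgroups contain $A$, so one of them is obtained for a set of $\omega$ of positive measure.
Since $\PP$ is an average of translates of $\mu$, it satisfies $\PP(G\cE_Q)\geq\mu(\cE_Q)>0$.
\end{proof}

\section{Purely exponential growth along a ray}\label{sec:exact}

Let $Q$ be given by Theorem~\ref{structure}.
Let $\fa_{\rm hr}$ be the span of the components of $\Psi$ of rank at least two.

\begin{prop}\label{frozen}
Every neighbourhood of $\lambda$ in $\fa_{\mathbf C}$ contains a non-empty relatively open subset of $\Sigma$, all of whose elements coincide with $\lambda$ on $\fa_{\rm hr}$.
\end{prop}

\begin{proof}
Consider the function
\[
\theta_\tau(g)=\int_{G\cE_Q}\phi(go)^{1+i\tau}d\PP(\phi).
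\]
It is a diagonal coefficient of the representation \eqref{pi}, and so is the integral over the complement of $G\cE_Q$.
By Proposition~\ref{random}(2), the spectral measure of $\theta_\tau$ is supported in $\Sigma$.

Disintegrate the restriction of $\PP$ to $G\cE_Q$ along the map $\phi\mapsto Q(\phi)$, whose image is identified with $G/Q$.
It is a multiple of $\int_Kk_*\PP_Q\,dk$, where $\PP_Q$ is a probability measure on $\cE_Q$.
The group $L$ has Jacobian $1$ at the base point of $G/Q$.
By \eqref{disint}, $l_*\PP_Q=\phi(lo)^2\PP_Q$ for $l\in L$.
So \eqref{pi} defines a unitary representation of $L$ on $L^2(\PP_Q)$, and we can write
\[
\int\phi(lo)^{1+i\tau}d\PP_Q(\phi)=\int\varphi_z^L(l)\,dm_\tau(z),
\]
where $m_\tau$ is a probability measure on the unitary parameters of $L$.
The function $ne^vlo\mapsto e^{(1+i\tau)\rho_Q(v)}\varphi^L_z(l)$ is an eigenfunction on $X$ with parameter $z+i\tau\rho_Q$.
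Using the definition of $\cE_Q$ and averaging over $K$, we see that $\theta_\tau$ is a positive multiple of $\int\varphi_{z+i\tau\rho_Q}dm_\tau(z)$. Hence
\[
z+i\tau\rho_Q\in\Sigma\qquad\text{for every }z\in\supp m_\tau .
\]

For $\tau=0$, the function on $L$ above is $\varphi_\lambda^L$.
Thus for small $\tau\neq0$, the support of $m_\tau$ contains a point $z$ as close to $\lambda$ as we wish.
This point is real.
Indeed, on a component of rank one it is close to $k_i\rho_{\Psi_i}\neq0$, so (U1) applies.
On the other components it equals $\rho_{\Psi_i}$, by (U2).

Let $\sigma\in\Sigma$ be close enough to $z+i\tau\rho_Q$.
Then $\im\sigma$ is close to $\tau\rho_Q$, so every root orthogonal to $\im\sigma$ lies in $\Psi$.
By (U3), $\sigma$ restricts to a unitary parameter of each simple factor of $L$.
On a factor of rank at least two, this restriction is close to $\rho_{\Psi_i}$, hence equal to it by (U2).
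\end{proof}

\begin{coro}\label{pure}
Let $a\in\fa_{\rm hr}\cap\fa^+$ be adapted to $\lambda$.
There are $c>0$ and a compact subset $\Omega$ of $G$ such that, for all large $t$,
\begin{equation}\label{lower}
|\Gamma\cap\Omega e^{ta}\Omega|\geq c\,e^{t\psi(a)} .
\end{equation}
\end{coro}

\begin{proof}
Set $B_t=e^{t(\rho-\lambda)(a)}T_{e^{ta}}$.
These operators are uniformly bounded for $t\geq0$, by Proposition~\ref{ground} and Lemma~\ref{asymptotic}.
Apply Proposition~\ref{frozen} to the neighbourhood of $\lambda$ given by Lemma~\ref{asymptotic}.
The resulting open subset of $\Sigma$ has a non-zero spectral subspace, and $\sigma(a)=\lambda(a)$ on it.
On this subspace, $B_t$ converges strongly to an injective operator.
So there are $f,f'\in L^2(\Gamma\backslash X)$ with $\liminf|\sca{B_tf}{f'}|>0$.
By uniform boundedness, we can take them in $C_c(\Gamma\backslash X)$.
Lemma~\ref{counting} completes the proof.
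\end{proof}

\section{Applications to group theory}\label{sec:appli}

\subsection{Zariski dense groups}

The next statement is the only one where Zariski density is used.

\begin{prop}\label{zariski}
Assume that $\Gamma$ is Zariski dense, and that \eqref{lower} holds for some $a\in\fa^+\setminus\{0\}$.
Then $\sca\lambda\alpha=\sca\rho\alpha$ for every simple root $\alpha$ with $\alpha(a)=0$.
\end{prop}

\paragraph{Setting.}
Write $a_t=e^{ta}$. Let $Z$ be the centralizer of $a$, and let $V^\pm$ be generated by the $U_\alpha$ with $\pm\alpha(a)>0$. Set $P_a=ZV^+$.
Let $\cE_a$ be the compact set of $\phi\in\cE$ such that $\nu_\phi$ is supported in $P_a\xi_0$.
Such a function satisfies $\phi(va_tx)=e^{t\psi(a)}\phi(x)$ for $v\in V^+$.
So $V^+$ and $a_t$ act trivially on $\cE_a$.

Disintegrate the measure representing $\phi_\Gamma$ over its projection $\bar\nu$ to $G/P_a$.
This gives $\phi_\Gamma=\int\phi_\zeta\,d\bar\nu(\zeta)$, with $\phi_{gP_a}\in g\cE_a$.
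Since $\phi_\Gamma$ is $\Gamma$-invariant, \eqref{nu} shows that for $\gamma\in\Gamma$,
\begin{equation}\label{fibre}
\gamma\phi_\zeta=\phi_{\gamma\zeta},\qquad\bar\nu(\gamma^{-1}E)=\int_E\phi_\zeta(\gamma o)\,d\bar\nu(\zeta).
\end{equation}
We work on a $\Gamma$-invariant conull set where the first identity holds.
Define $D(g)=g^{-1}\phi_{gP_a}\in\cE_a$. Then $D(\gamma ga_t)=D(g)$.

\begin{lemm}\label{constant}
There are $g\in G$ and $\phi_\infty\in\cE_a$ such that $\phi_{guP_a}=gu\phi_\infty$ for $\bar\nu$-almost every point $guP_a$ of the open cell $gV^-P_a$.
\end{lemm}

\begin{proof}
Let $\Gamma_t=\Gamma\cap\Omega a_t\Omega$.
Conjugation by $a_{-t}$ keeps bounded subsets of $P_a$ bounded.
So each $\gamma\in\Gamma_t$ can be written $\gamma=k_\gamma a_tg_\gamma^{-1}$, with $k_\gamma\in K$ and $g_\gamma$ in a compact set independent of $t$.
Fix a ball $B$ in $V^-$. The \emph{shadow} of $\gamma$ is
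\[
\mathcal O_\gamma=\gamma g_\gamma BP_a=\{h_\gamma(u)P_a:u\in B\},\qquad\text{where}\quad h_\gamma(u)=k_\gamma a_tua_{-t}.
\]
The elements $h_\gamma(u)$ are bounded, and $\gamma g_\gamma u=h_\gamma(u)a_t$.
Three facts follow, with a constant $C_B$ independent of $t$.
\begin{itemize}
\item We have $\phi_\zeta(\gamma o)\leq C_Be^{t\psi(a)}$ for $\zeta\in\mathcal O_\gamma$.
Indeed, if $\zeta=hP_a$ with $h=h_\gamma(u)$, then $\gamma o$ is at bounded distance from $ha_to$, and $\phi_\zeta(ha_to)=e^{t\psi(a)}\phi_\zeta(ho)$.
\item A point lies in at most $C_B$ of the shadows $\mathcal O_\gamma$, $\gamma\in\Gamma_t$.
Indeed, if $h_\gamma(u)^{-1}h_{\gamma'}(u')$ lies in $P_a$, then its conjugate by $a_{-t}$ is bounded, hence so is $\gamma^{-1}\gamma'$.
\item We have $D(g_\gamma u)=D(h_\gamma(u))$.
\end{itemize}

Let $\varepsilon>0$.
By Lusin's theorem, $\zeta\mapsto\phi_\zeta$ is continuous on a compact set $S$ with $\bar\nu(S)>1-\varepsilon$.
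By \eqref{lower} and the second fact, some $\gamma\in\Gamma_t$ satisfies $\bar\nu(\mathcal O_\gamma\setminus S)\leq c^{-1}C_B\varepsilon e^{-t\psi(a)}$.
By \eqref{fibre} and the first fact, the set $E=\gamma^{-1}(\mathcal O_\gamma\setminus S)$ has measure at most $c^{-1}C_B^2\varepsilon$.
The diameter of $h_\gamma(B)$ tends to zero as $t\to\infty$, and $D$ is uniformly continuous on bounded subsets of $\{h:hP_a\in S\}$.
By the third fact, for large $t$ the map $u\mapsto D(g_\gamma u)$ oscillates by at most $\varepsilon$ on $\{u\in B:g_\gamma uP_a\notin E\}$.

Apply this to the ball $B_j$ of radius $j$, with $\varepsilon$ small enough.
We get a bounded sequence $(g_j)$ in $G$, functions $\phi_j\in\cE_a$, and sets $E_j$ with $\bar\nu(E_j)\leq2^{-j}$, such that $D(g_ju)$ is $2^{-j}$-close to $\phi_j$ whenever $u\in B_j$ and $g_juP_a\notin E_j$.
We may assume that $g_j\to g$ and $\phi_j\to\phi_\infty$.
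Almost every $\zeta=guP_a$ lies in only finitely many $E_j$.
For large $j$ we can write $\zeta=g_ju_jP_a$, with $u_j\to u$.
Then $D(gu)=\lim(g_ju_j)^{-1}\phi_\zeta=\phi_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zariski}]
Let $Z_0$ be the stabilizer of $\phi_\infty$ in $Z$, and let $H$ be the Zariski closure of its identity component.
Let $\mathrm z\colon V^-ZV^+\to Z$ be the projection. It is a regular map on a Zariski open subset of $G$.
Set $\Gamma'=g^{-1}\Gamma g$.
Lemma~\ref{constant} and the identity $\gamma\phi_\zeta=\phi_{\gamma\zeta}$ give
\begin{equation}\label{holonomy}
\mathrm z(\gamma u)\in Z_0
\end{equation}
for every $\gamma\in\Gamma'$ and almost every $guP_a$ where the left side is defined.
By continuity, this holds at all such points of $\supp\bar\nu$.

Let $Y$ be a minimal non-empty closed $\Gamma$-invariant subset of $\supp\bar\nu$.
It is Zariski dense in $G/P_a$.
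So is each of its non-empty open subsets, because finitely many translates of such a subset cover $Y$.
Fix $u_0\in V^-$ with $gu_0P_a\in Y$.
Let $\gamma\in\Gamma'$ be such that $\mathrm z(\gamma u_0)$ is defined.
If $guP_a\in Y$ and $u$ is close to $u_0$, then $\mathrm z(\gamma u_0)^{-1}\mathrm z(\gamma u)$ is an element of $Z_0$ close to $1$, by \eqref{holonomy}. Hence
\[
\mathrm z(\gamma u_0)^{-1}\,\mathrm z(\gamma u)\in H .
\]
By Zariski density, first in $u$ and then in $\gamma$, this relation holds for all $(\gamma,u)\in G\times V^-$ where it makes sense.
Taking $\gamma=v^+u_0^{-1}$ and $u=u_0v^-$, we get $\mathrm z(v^+v^-)\in H$ for all small $v^\pm\in V^\pm$.

Differentiating, $\operatorname{Lie}H$ contains the projection $\mathfrak z'$ of $[\mathfrak v^+,\mathfrak v^-]$ to $\mathfrak z=\operatorname{Lie}Z$.
Now $\mathfrak v^-\oplus\mathfrak z'\oplus\mathfrak v^+$ is a non-zero ideal of $\operatorname{Lie}G$, so $\operatorname{Lie}H=\mathfrak z$.
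A linear Lie algebra contains the derived algebra of its algebraic hull \cite[Corollary~7.9]{Bor91}.
Hence $Z_0$ contains the connected semisimple group $Z_1$ with Lie algebra $[\mathfrak z,\mathfrak z]$.
As $Z_1$ has no non-trivial character, $\phi_\infty$ is constant on $Z_1o$.
But the restriction to $Z_1o$ of a function of $\cE_a$ is an eigenfunction for $Z_1$, whose parameter is the restriction of $\lambda$.
This restriction is dominant, so it equals half the sum of the positive roots of $Z_1$.
This is the required conclusion.
\end{proof}

\subsection{Growth gap}

\begin{proof}[Proof of Theorem~\ref{main}]
The Levi subsystem $\Psi$ partitions $\{1,\dots,n\}$ into blocks. Let $m$ be the largest size of a block.
Assume that $m\geq3$.
Then $\lambda_1=(m-1)/2$, and the coordinates equal to $\pm\lambda_1$ are the endpoints of the strings of length $m$.
Let $j$ be the number of such strings, and set
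\[
a=(1,\dots,1,0,\dots,0,-1,\dots,-1),
\]
with $j$ entries $1$ and $j$ entries $-1$.
This vector lies in $\fa_{\rm hr}$ and is adapted to $\lambda$.
By Corollary~\ref{pure} and Proposition~\ref{zariski}, $\lambda_i-\lambda_{i+1}=1$ whenever the entries $i$ and $i+1$ of $a$ agree.
Hence $j=1$ and $\lambda_2=(n-3)/2$.
Since $\lambda_1>\lambda_2$, we get $m\geq n-1$.
If $m=n-1$, then $n\geq4$ and $\lambda_2=(n-4)/2$, which is impossible.
So $m=n$ and $\lambda=\rho$. Then $\Gamma$ is a lattice, contrary to our assumption.

Therefore $m\leq2$, and all coordinates of $\lambda$ lie in $[-\frac12,\frac12]$.
As $\lambda_i=-\lambda_{n+1-i}$, we get $\lambda\leq\Theta$ on $\fa^+$.
By \eqref{upper}, $\psi_\Gamma\leq\rho+\Theta$.

The chamber $\fa^+$ is spanned by the vectors $v^{(k)}$, $1\leq k<n$, having $k$ entries $1$ and $n-k$ entries $-k/(n-k)$. We compute
\[
\rho(v^{(k)})=\frac{kn}2,\qquad\Theta(v^{(k)})=\frac n2\cdot\frac{\min(k,n-k)}{n-k}.
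\]
So $\Theta\leq\frac2n\rho$, and $(\rho+\Theta)(v)\leq\frac{n^2}2v_1$ on $\fa^+$.
Summing \eqref{upper} over a net in $\fa^+$ gives (1) and (2).
Functions of $C_c(\Gamma\backslash G)$ are dominated by $K$-invariant ones, so their coefficients are $O(\varphi_\lambda)$ by Proposition~\ref{ground}.
Since $\lambda\leq\frac2n\rho$, point (3) follows from \eqref{HC}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main BCD}]
Up to signs, $\Psi$ partitions the coordinates into blocks of type $A$ and one block of the same type as $G$, of some rank $q\geq0$.
The coordinates of $\lambda$ which do not come from a component of rank at least two have absolute value at most $1$.
Assume that $\lambda_1>1$, and set
\[
a=\sum_{|\lambda_i|=\lambda_1}\operatorname{sign}(\lambda_i)\,\mathbf e_i .
\]
This vector lies in $\fa_{\rm hr}\cap\fa^+$ and is adapted to $\lambda$, so Corollary~\ref{pure} and Proposition~\ref{zariski} apply.
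The simple root $\mathbf e_1-\mathbf e_2$ shows that $\lambda_1>\lambda_2$, so $a=\mathbf e_1$.
The other simple roots give $\lambda_i=\rho_i$ for all $i\geq2$.
The numbers $|\lambda_i|$ are thus distinct, so the blocks of type $A$ are singletons.
As $\lambda_1>1$, we have $q\geq2$, and $\lambda_2=\rho_2-(r-q)$.
Hence $q=r$ and $\Gamma$ is a lattice, a contradiction.

So $\lambda(v)\leq\sum_i|v_i|$.
Checking on the extreme rays of $\fa^+$ gives $\sum_i|v_i|\leq\frac2{r-1}\rho(v)$.
We conclude with \eqref{upper}.
\end{proof}

Nori asked when a Zariski dense discrete group which contains a lattice of a subgroup must be a lattice.
Chatterji and Venkataramana answered this for groups containing $\SL_3(\Z)$ as a block, using unipotent elements \cite{CV09}.
For large blocks, growth alone is enough, and cocompact lattices are allowed.

\begin{coro}
Let $(n+3)/2\leq m\leq n$.
A Zariski dense discrete subgroup $\Gamma$ of $\SL_n(\R)$ which contains a lattice of the block $\SL_m(\R)$ is a lattice.
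\end{coro}

\begin{proof}
Let $v=(1,0,\dots,0,-1)$.
The Howe--Moore theorem and Lemma~\ref{counting}, applied in $\SL_m(\R)$, give $\psi_\Gamma(v)\geq2(m-1)$.
This exceeds $(\rho+\Theta)(v)=n$.
\end{proof}

\subsection{Examples and counterexamples}

\paragraph{Without Zariski density.}
Endow $G$ with its Chevalley structure over $\Z$.

\begin{prop}\label{examples}
Let $Q\supset P$ be a parabolic subgroup, and let $L_i$ be the simple factors of $L$.
Let $\Gamma_i$ be a subgroup of $L_i(\Z)$, and let $\Gamma=(\prod_i\Gamma_i)\ltimes N_Q(\Z)$.
Then $\lambda_\Gamma$ is $W$-conjugate to $\lambda'=\sum_i\lambda_{\Gamma_i}$, where $\lambda_{\Gamma_i}$ is computed in $L_i$.
\end{prop}

\begin{proof}
The function $ne^vlo\mapsto e^{\rho_Q(v)}\prod_i\phi_{\Gamma_i}(l_io)$ is a positive $\Gamma$-invariant eigenfunction with parameter $\lambda'$.
Hence $E_0(\Gamma)\geq\|\rho\|^2-\|\lambda'\|^2$ \cite{Sul87}.
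As $N_Q(\Z)$ is cocompact in $N_Q$, the space $L^2(\Gamma\backslash G)$ contains the representation induced from $L^2(\prod_i\Gamma_i\backslash L)$, seen as a representation of $LN_Q$.
Since $\exp\fa_Q$ is abelian and commutes with $L$, this weakly contains the representation induced from $L\exp(\fa_Q)N_Q$, with $\exp\fa_Q$ acting trivially.
So $\lambda'\in\Sigma$, and $E_0(\Gamma)$ is reached at $\lambda'$.
\end{proof}

Taking $\Gamma_i=L_i(\Z)$ gives the parameter $\rho_\Psi$.
Replacing a factor $\SL_2(\Z)$ by a subgroup with critical exponent $\delta>1/2$ in the hyperbolic plane gives $k_i=2\delta-1$.
For $\SL_{n-1}(\Z)\ltimes\Z^{n-1}$ we get $\lambda_\Gamma=\rho-\Theta$, which is exactly the value behind Quint's inequality.
Theorem~\ref{main} therefore fails without Zariski density.

\begin{proof}[Proof of Corollary~\ref{gap}]
If $\Gamma$ is not a lattice, the subgroup $Q$ of Theorem~\ref{structure} is proper.
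Then $E_0(\Gamma)\geq\|\rho\|^2-\|\rho_\Psi\|^2=\|\rho_Q\|^2$.
By Proposition~\ref{examples}, each of these values is attained.
\end{proof}

\paragraph{Without splitness.}
For $n\geq3$, Fr\k{a}czyk and Oh \cite{FO24} deform cocompact lattices of $\mathrm{SO}(n,1)$ into Zariski dense subgroups of $\mathrm{SO}(n,2)$ whose growth indicator is close to $(2-\frac2n)\rho$ in some direction.
So in non-split groups, a Zariski dense non-lattice can have nearly maximal growth in a direction.
The group $\mathrm{SO}(3,2)$ is split, and the case $n=3$ shows that the bound in Theorem~\ref{main BCD} cannot be replaced by $\psi_\Gamma\leq\rho$.

\section{Comments and questions}\label{sec:comments}

\paragraph{Temperedness.}
Our argument does not exclude components of rank one in $\Psi$, because their parameters are not isolated.
Is $L^2(\Gamma\backslash\SL_n(\R))$ tempered for every Zariski dense non-lattice $\Gamma$, when $n\geq3$?
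We also do not know whether the ratio $h_\Gamma/h_G$ can approach $1/2$ for such groups as $n$ grows.

\paragraph{Other groups.}
Theorem~\ref{structure}, Corollary~\ref{pure} and Proposition~\ref{zariski} hold in the split exceptional groups.
We have not listed the Levi subsystems which they leave for Zariski dense subgroups.
In non-split groups, leafwise measures may live on proper subgroups of the root groups, and Lemma~\ref{roots} has to be replaced.
What is the set of ground parameters in this case?

\end{document}
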